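\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[english]{babel}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cY}{\mathcal{Y}}

\begin{document}

\title{\bf On the Global Exact Controllability of the One-Dimensional Compressible Navier--Stokes System}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove global exact boundary controllability results for the one-dimensional barotropic Navier--Stokes system, in the class of strong solutions with positive density. First, every initial state in $H^1$, whatever its size, is driven exactly to any smooth trajectory that has a particle crossing the domain. Then, every such state is driven exactly to rest, in a time that does not depend on the initial state, although the system linearized at rest is not null controllable. The proofs use the return method: the initial fluid is carried out of the domain by a fast translation, which is transmitted from the boundary through layers of very light fluid. As a consequence, we also obtain local exact controllability to rest in dimensions two and three.
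\end{abstract}

\tableofcontents

\section{Introduction}

Fix $L>0$ and $T>0$. In what follows, $C$ denotes a positive constant that may change from line to line, and $L^2(H^2)$, $C^0(H^1)$, etc.\ are the usual spaces of functions of time with values in a Sobolev space. We are concerned with the system
\begin{equation}\label{NS}
\left\{
\begin{array}{lcl}
\rho_t+(\rho u)_x=0 &\mbox{in}& (0,T)\times(0,L),\\[2pt]
\rho(u_t+uu_x)-\mu u_{xx}+p(\rho)_x=0 &\mbox{in}& (0,T)\times(0,L),\\[2pt]
\rho(0,\cdot)=\rho_0,\quad u(0,\cdot)=u_0 &\mbox{in}& (0,L).
\end{array}
\right.
\end{equation}
It describes a viscous barotropic gas in a pipe. Here $\rho$ is the density, $u$ is the velocity, $\mu>0$ is a constant viscosity, and the pressure is $p(\rho)=a\rho^\gamma$ with $a>0$ and $\gamma\geq1$. The controls are the velocities $u(\cdot,0)$ and $u(\cdot,L)$ and the density of the incoming gas. As in \cite{EGGP}, we write no boundary conditions and recover the controls as traces of the solution.

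A {\it strong solution} is a solution such that
\[
\rho\in C^0([0,T];H^1(0,L)),\quad \rho>0,\quad
u\in L^2(0,T;H^2(0,L))\cap H^1(0,T;L^2(0,L)).
\]
In particular, the velocity controls belong to $H^{3/4}(0,T)$. The only assumption on the initial state will be
\begin{equation}\label{data}
\rho_0,\,u_0\in H^1(0,L),\qquad \min_{[0,L]}\rho_0>0 .
\end{equation}

The two main results are the following.

\begin{thm}\label{thm1}
Let $(\bar\rho,\bar u)$, with $\bar\rho>0$, be a $C^\infty$ solution to the two equations in \eqref{NS} on $[0,T]\times[-\delta,L+\delta]$, for some $\delta>0$. Assume that some integral curve of $\xi'=\bar u(t,\xi)$ meets both $\{x<0\}$ and $\{x>L\}$. Then, for any $(\rho_0,u_0)$ satisfying \eqref{data}, there exists a strong solution to \eqref{NS} such that
\[
(\rho,u)(T,\cdot)=(\bar\rho,\bar u)(T,\cdot)\quad\mbox{in}\quad(0,L).
\]
\end{thm}

\begin{thm}\label{thm2}
Let $\bar\rho>0$ be a constant. There exists $T_*>0$, depending only on $\bar\rho$, $L$, $\mu$, $a$ and $\gamma$, with the following property. For any $T>T_*$ and any $(\rho_0,u_0)$ satisfying \eqref{data}, there exists a strong solution to \eqref{NS} such that
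\[
(\rho,u)(T,\cdot)=(\bar\rho,0)\quad\mbox{in}\quad(0,L).
\]
\end{thm}

\begin{remark}
It follows that {\it every steady state is reached exactly from every initial state, in a time independent of the latter}. Indeed, the flux $j=\bar\rho\bar u$ of a steady state is constant. If $j=0$, we are in the case of Theorem~\ref{thm2}. If $j\neq0$, then $\mu\bar u'=j\bar u+p(j/\bar u)+{\rm const}$, so the state extends smoothly beyond $[0,L]$, and Theorem~\ref{thm1} applies for $T>\int_0^L|\bar u|^{-1}dx$. For constant states, this condition is $T>L/|\bar u|$.
\end{remark}

Theorem~\ref{thm2} has a consequence in a smooth bounded domain $\Omega\subset\R^N$, with $N=2$ or $3$. Let $\mu>0$ and $2\mu+N\mu'\geq0$, and consider the system
\begin{equation}\label{NSN}
\left\{
\begin{array}{l}
\rho_t+\operatorname{div}(\rho u)=0,\\[2pt]
\rho(u_t+u\cdot\nabla u)-\mu\Delta u-(\mu+\mu')\nabla\operatorname{div}u+\nabla p(\rho)=0,
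\end{array}
\right.
\end{equation}
with controls on the whole boundary.

\begin{thm}\label{thm3}
Let $\bar\rho>0$ be a constant. There exist $T,\delta>0$ such that, if $\|(\rho_0-\bar\rho,u_0)\|_{H^3(\Omega)}\leq\delta$, then \eqref{NSN} has a solution in $(0,T)\times\Omega$ equal to $(\rho_0,u_0)$ at $t=0$ and to $(\bar\rho,0)$ at $t=T$. This solution is continuous in $[0,T]\times\overline\Omega$ and satisfies $\rho>0$, $\rho\in C^0(H^1)$ and $u\in L^2(H^2)\cap H^1(L^2)$.
\end{thm}

Our starting point is the argument of Ara\'ujo, Fern\'andez-Cara and Souza \cite{AFS} for the Burgers-$\alpha$ systems, which builds on Chapouly \cite{Chapouly} and on Coron's return method \cite{Coron,Coron1}. There, a velocity $\lambda(t)$, independent of $x$ and with integral larger than $L$, carries the initial state out of the interval. This velocity is created by a force $\lambda'(t)$ that acts everywhere. We use the same sweeping mechanism, and we meet three obstacles:

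\begin{itemize}
\item No force is available. For the viscous Burgers equation, small-time global null controllability is lost when the force is removed \cite{GI}. Here, we enclose the initial gas in a box that moves at a large constant speed, and we replace the rear wall of the box by a layer of very light gas. Such a layer has almost no inertia but has the full viscosity $\mu$, so it can transmit any prescribed stress.

\item The layers must fit exactly, and the data are large. We build them by solving a Cauchy problem in the {\it space} variable, in a Gevrey class in time. The only small parameter is the mass of the layer.

\item The new gas has to be stopped. This leaves a density error that decays exponentially but does not vanish. To cancel it by preparing the incoming gas, one must solve an unstable problem backwards in time. We show by a Runge-type argument that the required preparation can be made arbitrarily small.
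\end{itemize}

Let us compare with earlier work. Ervedoza, Glass, Guerrero and Puel \cite{EGGP} proved the local exact controllability of \eqref{NS} to constant states with $\bar u\neq0$, for $T>L/|\bar u|$ and small perturbations in $H^3$. Ervedoza and Savel \cite{ES} treated non-constant trajectories whose flow sweeps the interval, again locally. Local results in higher dimensions and for larger systems can be found in \cite{EGG,Molina,Tao}; see also \cite{Amosova}, and \cite{KSV} for local Lagrangian controllability. At rest, the linearized system is not null controllable by localized or boundary controls \cite{RR,CRR,Maity}. The inviscid system was studied with the return method in \cite{Glass}. To the best of our knowledge, no exact controllability result for large data was known for \eqref{NS}, and the controllability to rest was open even for small data. Theorem~\ref{thm1} removes the smallness assumption of \cite{EGGP} without increasing the time. It does the same for \cite{ES} when the target is smooth and solves the equations slightly beyond $[0,L]$. Theorems~\ref{thm2} and~\ref{thm3} cover the case $\bar u=0$, which is excluded in \cite{EGGP,EGG}.

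Several tools come from elsewhere. Cauchy problems in the space variable with Gevrey data are a classical way to control parabolic equations, see \cite{GL,LR}. Formula \eqref{JPsi} is a version of the representation formula of Kazhikhov and Shelukhin \cite{KS}. Analyticity in time is obtained by Angenent's parameter trick \cite{Angenent}. Runge approximation was used in fluid control, in a different form, in \cite{GH}.

The plan is as follows. Section~\ref{sec:prelim} contains the functional setting and two regularity results. Theorem~\ref{thm1} is proved in Section~\ref{sec:traj}, and Theorems~\ref{thm2} and~\ref{thm3} in Section~\ref{sec:rest}. Section~\ref{sec:comments} discusses what remains open.

\section{Preliminaries}\label{sec:prelim}

After replacing $\rho$ by $\rho/\mu$ and changing $a$, we can assume that $\mu=1$ in \eqref{NS}.

\subsection{Notation and elementary results}

Let $I$ and $Y$ be compact intervals of times and labels. A {\it body} is a pair $(r,X)$ such that $r\in H^1(Y)$ and $J:=X_y\in C^0(I;H^1(Y))$ are positive, $X_t\in L^2(H^2)\cap H^1(L^2)$ and
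\begin{equation}\label{Lag}
rX_{tt}=S_y,\qquad S:=\frac{J_t}{J}-p\Big(\frac rJ\Big)\qquad\mbox{in}\quad I\times Y .
\end{equation}
This is the Lagrangian form of our system. The formulas $\rho(t,X)=r/J$ and $u(t,X)=X_t$ define a strong solution on the moving interval $X(t,Y)$, and $S=u_x-p(\rho)$ is the stress. The {\it trace} of the particle $y$ is the pair $(\xi,\varrho)=(X,r/J)(\cdot,y)$, that is, its position and its density as functions of time.

We will often use the following {\it gluing principle}. Assume that two strong solutions are defined on the two sides of a curve $x=\xi(t)$, and that both satisfy $u=\xi'$ and $\rho=\varrho$ on this curve. Then both satisfy $u_x=-\varrho'/\varrho$ there, by the continuity equation. Hence $\rho$, $u$ and $u_x$ have no jump, and the union is a strong solution.

For $\Lambda\geq1$, let $\cG_\Lambda(I)$ be the set of $f\in C^\infty(I)$ such that $|f^{(k)}|\leq\Lambda^{k+1}k!^2$ for all $k\geq0$. The union of these sets is the Gevrey class of order $2$. It is stable under sums, products, derivatives and exponentials, with new constants $\Lambda$ that depend only on the old ones. A {\it path} is a pair $(\xi,\varrho)$, with $\varrho>0$, such that $\xi$ and $\log\varrho$ belong to this class. We fix a function $\theta:\R\to[0,1]$ of Gevrey order $3/2$, with $\theta=0$ in $(-\infty,0]$ and $\theta=1$ in $[1,\infty)$.

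Now, let $I$ be a closed interval, possibly $\R$. Let $\eta(y)=\eta_0e^{-\phi(y)}$, where $\eta_0>0$, $\phi\in C^1([0,\ell])$, $\phi(0)=0$ and $\phi'>0$. Given a continuous weight $\omega(t,y)>0$, we set
\[
\|f\|_\omega=\sum_{k\geq0}f_k,\qquad
f_k:=\frac1{k!^2}\sup_{I\times[0,\ell]}\omega\,\eta^k\,|\partial_t^kf| .
\]
We denote by $\cA_\omega$ the Banach space of functions with finite norm whose time derivatives are all continuous in $(t,y)$. If $\omega=1$, we write $\cA$ and $\|f\|$, and we set $[f]=\sum_{k\geq1}f_k$. Finally, for $r=r(y)\geq0$, let
\[
K_rf(t,y)=\int_0^yr(y')\int_0^{y'}f(t,y'')\,dy''\,dy' .
\]

\begin{lem}\label{lem:alg}
\begin{enumerate}
\item[(a)] $\|fg\|_{\omega\omega'}\leq\|f\|_\omega\|g\|_{\omega'}$.
\item[(b)] The logarithm is Lipschitz-continuous, with constant $4$, from the convex set $\{H\in\cA: H\geq1/2,\ [H]\leq1/4\}$ into $\cA$.
\item[(c)] If $I$ is compact, $t_*\in I$ and $F=\int_{t_*}^tf$, then $\sup|F|\leq|I|\,\|f\|$ and $[F]\leq\eta_0\|f\|$.
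\item[(d)] If $\omega$ is nonincreasing in $y$, $r\leq c_1\phi'$ and $1\leq c_2\phi'$, then
\[
\|K_r\partial_tf\|_\omega\leq\frac{c_1c_2}{\eta(\ell)}\,\|f\|_\omega .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) follows from Leibniz's formula, since $\binom kj j!^2(k-j)!^2\leq k!^2$. Part (c) is immediate.

For (b), let $g=1/H$. We have $g_0\leq2$. Differentiating $gH=1$, we get $g_k\leq2\sum_{j=1}^kH_jg_{k-j}$ for $k\geq1$. The partial sums $\Sigma_n$ of the $g_k$ thus satisfy $\Sigma_n\leq2+\Sigma_n/2$, whence $\|1/H\|\leq4$. The set contains the function $1$, and it remains to write
\[
\log H-\log\widetilde H=(H-\widetilde H)\int_0^1\big(\widetilde H+\sigma(H-\widetilde H)\big)^{-1}d\sigma .
\]

For (d), we use twice the inequality $\int_0^y\phi'\eta^{-k-1}\leq\eta(y)^{-k-1}/(k+1)$. This gives
\[
\omega\,|\partial_t^kK_r\partial_tf|\leq f_{k+1}\,(k+1)!^2\,\frac{c_1c_2}{(k+1)^2}\,\eta^{-k-1}.
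\]
Hence $(K_r\partial_tf)_k\leq c_1c_2\,\eta(\ell)^{-1}f_{k+1}$, and we sum over $k$.
\end{proof}

\subsection{Well-posedness in a moving box}

We recall a classical theorem of Kazhikhov, see \cite{Kaz,AKM}. Let $Y$ be a compact interval, let $v_0\in H^1(Y)$ be positive and let $w_0\in H^1_0(Y)$. Then the problem
\begin{equation}\label{mass}
v_t=w_y,\qquad w_t=\Big(\frac{w_y}v-av^{-\gamma}\Big)_y,\qquad w|_{\partial Y}=0,\qquad (v,w)|_{t=0}=(v_0,w_0)
\end{equation}
has a unique global solution such that, on any bounded time interval, $v$ is bounded from below by a positive constant and
\[
(v,w)\in\mathcal E:=H^1(H^1)\times\big(L^2(H^2\cap H^1_0)\cap H^1(L^2)\big).
\]

\begin{prop}\label{prop:box}
Assume \eqref{data} and let $V>0$. There exists a body, defined for all $t\geq0$, that occupies $[Vt-1,Vt+L+1]$ at time $t$ and whose initial state in $[0,L]$ is $(\rho_0,u_0)$. The trace of its left end is a path on any compact interval contained in $(0,\infty)$.
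\end{prop}

\begin{proof}
Extend the data to $H^1$ functions on $[-1,L+1]$, with $\rho_0>0$ and with $u_0=V$ at both ends. Take the label $y=\int_{-1}^x\rho_0$, so that $r=1$. Then \eqref{Lag} becomes \eqref{mass} for $v=J$ and $w=X_t-V$. This furnishes the body. Its left end is at $Vt-1$, so it is enough to show that $v(\cdot,0)$ is analytic in $(0,\infty)$.

Fix a time interval $[0,T']$ and consider the mapping
\[
\mathcal H(\sigma,v,w)=\Big(v_t-\sigma w_y,\ \ w_t-\sigma\Big(\frac{w_y}v-av^{-\gamma}\Big)_y,\ \ v(0)-v_0,\ \ w(0)-w_0\Big).
\]
Since $C^0(H^1)$ is a Banach algebra, $\mathcal H$ is real-analytic from $\R\times\{(v,w)\in\mathcal E:v>0\}$ into $L^2(H^1)\times L^2(L^2)\times H^1\times H^1_0$. At $\sigma=1$ and at our solution, its differential in $(v,w)$ is
\[
(\dot v,\dot w)\mapsto\big(\dot v_t-\dot w_y,\ \ \dot w_t-(\dot w_y/v+\beta\dot v)_y,\ \ \dot v(0),\ \ \dot w(0)\big),
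\]
where $\beta=a\gamma v^{-\gamma-1}-w_y/v^2\in L^2(H^1)$.

This is an isomorphism. Indeed, $\partial_t-\partial_y(v^{-1}\partial_y)$ has maximal $L^2$ regularity, as one sees by multiplying by $\dot w_{yy}$. Moreover, $\|\beta\dot v\|_{L^2(H^1)}\leq C\|\dot v\|_{L^\infty(H^1)}$. On a time interval of length $\tau$, the contribution of $\dot w$ to the last norm is at most $\sqrt\tau\,\|\dot w\|_{L^2(H^2)}$. So the linear system is uniquely solved by contraction on finitely many consecutive intervals.

The curve $\sigma\mapsto(v,w)(\sigma t,y)$ is continuous in $\mathcal E$ and consists of zeros of $\mathcal H$. By the analytic implicit function theorem, it is analytic near $\sigma=1$. Evaluating $v$ at $(t,0)$, with $t>0$, we get the result.
\end{proof}

\subsection{Smoothing effect along particles}

The density gains no regularity in space. However, it does gain regularity in time along the flow.

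\begin{prop}\label{prop:gev}
Consider a $C^\infty$ solution with positive density in an open subset of the $(t,x)$ plane. The trace of any particle is a path on any compact time interval during which the particle stays in this set.
\end{prop}

\begin{proof}
The statement is local. We take labels with $r=1$ near a point $(t_0,y_0)$ and set $q=aJ^{-\gamma}$ and $\mathcal L=J\partial_t-\partial_y^2$. From \eqref{Lag} we have $S_{yy}=J_{tt}$ and, therefore,
\begin{equation}\label{poly}
J_t=J(S+q),\qquad q_t=-\gamma q(S+q),\qquad \mathcal LS=J(S+q)\big((\gamma-1)q-S\big).
\end{equation}

Fix a small $d_0\leq1$. For $0<d<d_0$, let $Q_d$ be the square $\max(|t-t_0|,|y-y_0|)\leq d_0-d$. Let $|\cdot|_d$ be the parabolic H\"older norm on $Q_d$, with exponents $1/4$ in $t$ and $1/2$ in $y$. It is submultiplicative. For smooth $f$ and $0<h<d$, one has
\begin{equation}\label{schauder}
|f_t|_d\leq C\big(h^{-2}|f|_{d-h}+h^{-1}|\mathcal Lf|_{d-h}\big).
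\end{equation}
To see this, apply the scaled interior Schauder estimate (see \cite{Krylov}) to $f-f(Z)$, in the parabolic cylinder of radius $h$ centered at $Z\in Q_d$. In the cylinder of radius $h/2$, it bounds both $\sup|f_t|$ and $h^{1/2}$ times the H\"older seminorm of $f_t$ by $C(h^{-3/2}|f|_{d-h}+|\mathcal Lf|_{d-h})$. For pairs of points at parabolic distance at least $h/2$, we use the bound on $\sup|f_t|$. This gives \eqref{schauder}.

Let us set
\[
\alpha_k=\frac1{k!^2}\,\max_{f\in\{1,S,J,q\}}\ \sup_{0<d<d_0}d^{2k}|\partial_t^kf|_d,
\qquad A_k=\sum_{i+j+l=k}\alpha_i\alpha_j\alpha_l .
\]
These numbers are finite, and $\alpha_k\leq A_k$ because $\alpha_0\geq1$. If $F$ is a fixed polynomial of degree at most three in $(S,J,q)$, Leibniz's formula gives $d^{2k}|\partial_t^kF|_d\leq Ck!^2A_k$. This applies to the three right-hand sides in \eqref{poly}. Next,
\[
\mathcal L\partial_t^kS=\partial_t^k(\mathcal LS)-\sum_{i=0}^{k-1}\binom k{i+1}\partial_t^i\big(J(S+q)\big)\,\partial_t^{k-i}S .
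\]
Since $\binom k{i+1}\leq k\binom ki$, we get $d^{2k}|\mathcal L\partial_t^kS|_d\leq C(k+1)k!^2A_k$.

We now use \eqref{schauder} with $f=\partial_t^kS$ and $h=d/(k+2)$, for which $(d/(d-h))^{2k}\leq e^2$. It yields $d^{2k+2}|\partial_t^{k+1}S|_d\leq C(k+1)!^2A_k$. The same bound holds for $J$ and $q$, by \eqref{poly}. Thus,
\[
\alpha_{k+1}\leq CA_k\qquad\forall k\geq0 .
\]
By induction, the $\alpha_k$ are dominated by the Taylor coefficients of the analytic solution $g(\zeta)$ to $g=\alpha_0+C\zeta g^3$ near $\zeta=0$. Hence $\alpha_k\leq C^{k+1}$.

So $S$, $J$ and $q$ are of Gevrey order $2$ in $t$, uniformly near $(t_0,y_0)$. The same is true for $S_{yy}=J_{tt}$ and, by interpolation in $y$, for $S_y$. Since $\xi''=S_y$ and $(\log\varrho)'=-(S+q)$, the proof is complete.
\end{proof}

\section{Controllability to the trajectories}\label{sec:traj}

We first show that a layer of any length can be attached to any path, provided its mass is small. Then, we use four such layers to exchange the initial gas for the target one.

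\subsection{Light layers}

\begin{prop}\label{prop:layer}
Let $I$ be a compact interval and let $\Lambda\geq1$. There exist $\Lambda'=\Lambda'(I,\Lambda)$ and, for each $\ell>0$, a number $m_0=m_0(I,\Lambda,\ell)>0$ with the following property. Let $t_*\in I$, and let $(\xi,\varrho)$ be a path such that $\xi'$ and $\log(\varrho/\varrho(t_*))$ belong to $\cG_\Lambda(I)$. Let $r:[0,\ell]\to(0,\Lambda]$ be Lipschitz-continuous, with
\[
r(0)=\varrho(t_*)\quad\mbox{and}\quad m:=\int_0^\ell r\leq m_0 .
\]
Assume that either $t_*=\min I$ or $\max r\leq m_0$. Then:
\begin{enumerate}
\item[(a)] There exists a body $(r,X)$ on $I\times[0,\ell]$ with $J(t_*,\cdot)=1$ whose trace at $y=0$ is $(\xi,\varrho)$. The function $J$ and all its time derivatives are Lipschitz-continuous, and $\log J(\cdot,y)\in\cG_{\Lambda'}(I)$ for all $y$. In particular, $e^{-\Lambda'}\leq J\leq e^{\Lambda'}$.
\item[(b)] Let $t_*\in I'\subset I$ and $\ell'\leq\ell$. Let $(r,\widetilde X)$ be a body on $I'\times[0,\ell']$ with $\widetilde J(t_*,\cdot)=1$ and with trace $(\xi,\varrho)$ at $y=0$. If the time derivatives of $\widetilde J$ are continuous and $\log\widetilde J(\cdot,y)\in\cG_\Lambda(I')$ for all $y$, then $\widetilde X=X$ on $I'\times[0,\ell']$.
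\end{enumerate}
By reflection, the same holds with labels in $[-\ell,0]$.
\end{prop}

It is important that $\Lambda'$ does not depend on $\ell$. Thanks to this, the physical length of the layer can be made as large as we wish before its mass is chosen.

\begin{proof}
{\bf Step 1: A fixed-point equation.} For a body with $J(t_*,\cdot)=1$, the function $\Psi=\int_{t_*}^tS$ is given by
\begin{equation}\label{PsiJ}
\Psi=\log J-ar^\gamma\int_{t_*}^tJ^{-\gamma}.
\end{equation}
The function $H=J^\gamma e^{-\gamma\Psi}$ then satisfies $H_t=a\gamma r^\gamma e^{-\gamma\Psi}$. So \eqref{PsiJ} is equivalent to
\begin{equation}\label{JPsi}
\log J=\Psi+\frac1\gamma\log H,\qquad H=1+a\gamma r^\gamma\int_{t_*}^te^{-\gamma\Psi}>0 .
\end{equation}
We write $J=J(\Psi)$. Let $\Psi^0(t)$ be the right-hand side of \eqref{PsiJ} for $r=\varrho(t_*)$ and $J=\varrho(t_*)/\varrho$. The trace at $y=0$ is $(\xi,\varrho)$ if and only if $\Psi(\cdot,0)=\Psi^0$ and $X=\xi+\int_0^yJ$. With the notation $Df=f-f(t_*,\cdot)$, equation \eqref{Lag} reads $\Psi_y=r\,DX_t$. Therefore, we have to solve
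\begin{equation}\label{fix}
\Psi=\mathcal F(\Psi):=\Psi^0+D\Big(\xi'(t)\int_0^yr+K_r\partial_tJ(\Psi)\Big).
\end{equation}

\noindent{\bf Step 2: Choice of the space.} Let us set
\[
M=1+2\Lambda+a\Lambda^\gamma(|I|+1)e^{2\gamma\Lambda},\qquad
\phi(y)=\frac y\ell+\frac1m\int_0^yr,
\]
and let us fix $\eta_0\leq1/(2\Lambda)$ such that $a\gamma\Lambda^\gamma e^{\gamma M}\eta_0\leq1/4$. Note that $\eta(\ell)=e^{-2}\eta_0$. A function that belongs to $\cG_\Lambda(I)$ for all $y$ has norm at most $2\Lambda$. Hence $\|\Psi^0\|\leq M-1$, by Lemma~\ref{lem:alg}(a),(c).

Assume that $\|\Psi\|\leq M$. Then $[H]\leq1/4$. If $t_*=\min I$, we have $H\geq1$. In the other case, $H\geq1/2$ as soon as $a\gamma m_0^\gamma|I|e^{\gamma M}\leq1/2$. By Lemma~\ref{lem:alg}(a)--(c), the mappings $\Psi\mapsto\log J(\Psi)$ and $\Psi\mapsto J(\Psi)$ are bounded and Lipschitz-continuous on this ball of $\cA$, with a constant $C_1$ that depends on $I$ and $\Lambda$, but not on $\ell$ or $r$.

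\smallskip
\noindent{\bf Step 3: Conclusion.} We apply Lemma~\ref{lem:alg}(d) with $c_1=m$ and $c_2=\ell$. On the ball, we find that
\[
\|\mathcal F(\Psi)-\Psi^0\|\leq4\Lambda m+\frac{2e^2C_1\ell}{\eta_0}\,m,\qquad
\|\mathcal F(\Psi)-\mathcal F(\widetilde\Psi)\|\leq\frac{2e^2C_1\ell}{\eta_0}\,m\,\|\Psi-\widetilde\Psi\| .
\]
If $m_0$ is small, $\mathcal F$ is a contraction of the ball. Its fixed point satisfies $|\partial_t^k\log J|\leq C_1(e^2/\eta_0)^kk!^2$, which defines $\Lambda'$. By \eqref{fix}, $\Psi$ and its time derivatives are $C^1$. By \eqref{JPsi}, $J$ and its time derivatives are Lipschitz-continuous. This proves (a).

In case (b), formula \eqref{PsiJ} shows that $\widetilde\Psi$ is a solution to \eqref{fix} on $I'\times[0,\ell']$ with norm at most $M-1$. The contraction estimate holds on this smaller rectangle, with the same $\eta$ and the same constants. Thus $\widetilde\Psi=\Psi$ there.
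\end{proof}

\subsection{Global exact controllability}

The next result is the common core of Theorems~\ref{thm1} and~\ref{thm2}.

\begin{prop}\label{prop:exchange}
Let $0<\tau_1<\tau_2$, and let $(\bar\xi,\bar\varrho)$ be a path on $[\tau_1,\tau_2]$ with $\bar\xi(\tau_1)<0$ and $\bar\xi(\tau_2)\geq L$. Let $\xi_-<\min(0,\bar\xi)$ be a smooth function. Let $(\bar\rho,\bar u)$ be a strong solution in $\{\tau_1\leq t\leq\tau_2,\ \xi_-(t)\leq x\leq\bar\xi(t)\}$, with $\bar u=\bar\xi'$ and $\bar\rho=\bar\varrho$ on $x=\bar\xi(t)$. Then, for any $(\rho_0,u_0)$ satisfying \eqref{data}, there exists a strong solution to \eqref{NS} on $[0,\tau_2]$ that coincides with $(\bar\rho,\bar u)$ at time $\tau_2$.
\end{prop}

\begin{proof}
Let us set $V=(L+2)/\tau_1$, $t_1=1/V$ and $t_2=\tau_1$. Let us also fix $t_3\in(\tau_1,\tau_2)$ such that $\bar\xi(t_3)<0$. We denote by $\mathsf O$ the body furnished by Proposition~\ref{prop:box}. It covers $[0,L]$ up to time $t_1$, and its left end is at $L+1$ at time $t_2$. In the sequel, $\varepsilon>0$ is a small parameter, chosen last.

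\smallskip
\noindent{\bf Step 1: A layer behind the old gas and a layer ahead of the new one.} We use Proposition~\ref{prop:layer} to attach
\begin{itemize}
\item a layer $\mathsf A$, defined on $[t_1,t_3]\times[-\ell,0]$, to the left end of $\mathsf O$;
\item a layer $\mathsf B$, defined on $[\tau_1,\tau_2]\times[0,\ell]$, to the path $(\bar\xi,\bar\varrho)$.
\end{itemize}
In both cases, $t_*$ is the first time of the interval. The function $r$ takes the required value at $y=0$, is affine for $|y|\leq\varepsilon$ and is equal to $\varepsilon$ for $|y|\geq\varepsilon$. Its integral tends to $0$ with $\varepsilon$, so the proposition applies for small $\varepsilon$, with a constant $\Lambda'$ independent of $\ell$ and $\varepsilon$. Since $J\geq e^{-\Lambda'}$, we can fix $\ell$, independent of $\varepsilon$, so that the far ends of the layers satisfy
\[
\xi^{\mathsf A}:=X^{\mathsf A}(\cdot,-\ell)<0\quad\mbox{and}\quad\xi^{\mathsf B}:=X^{\mathsf B}(\cdot,\ell)>L
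\]
at all times. The densities at these ends are $\varrho^{\mathsf A}=\varepsilon/J^{\mathsf A}(\cdot,-\ell)$ and $\varrho^{\mathsf B}=\varepsilon/J^{\mathsf B}(\cdot,\ell)$.

The particles with $|y|\leq\varepsilon$ stay within a distance $\varepsilon e^{\Lambda'}$ of the particle $y=0$. Hence, for small $\varepsilon$, the Eulerian densities satisfy
\begin{equation}\label{light}
\rho^{\mathsf A}(t_2,\cdot)\leq\varepsilon e^{\Lambda'}\ \mbox{ in }\ [\xi^{\mathsf A}(t_2),L],\qquad
\rho^{\mathsf B}(t_3,\cdot)\leq\varepsilon e^{\Lambda'}\ \mbox{ in }\ [0,\xi^{\mathsf B}(t_3)].
\end{equation}

\noindent{\bf Step 2: From one layer to the other.} Let $\chi$ be a Gevrey function of order $2$, equal to $1$ near $t_2$ and to $0$ near $t_3$. We define a path on $[t_2,t_3]$ by
\[
\xi=\chi\,\xi^{\mathsf A}+(1-\chi)\,\xi^{\mathsf B},\qquad
\log\varrho=\chi\log\varrho^{\mathsf A}+(1-\chi)\log\varrho^{\mathsf B}.
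\]
The term $\log\varepsilon$ cancels in $\log(\varrho/\varrho(t_*))$. Consequently, there exists $\Lambda_1\geq2\Lambda'$, independent of $\varepsilon$, such that $\xi$, $\xi'$ and $\log(\varrho/\varrho(t_*))$ belong to $\cG_{\Lambda_1}([t_2,t_3])$ for $t_*\in\{t_2,t_3\}$. We attach two layers to this path:
\begin{itemize}
\item $\mathsf C^+$, with $y\in[0,\ell_1]$, $t_*=t_2$ and $r(y)=\rho^{\mathsf A}\big(t_2,\min(\xi(t_2)+y,L)\big)$;
\item $\mathsf C^-$, with $y\in[-\ell_1,0]$, $t_*=t_3$ and $r(y)=\rho^{\mathsf B}\big(t_3,\max(\xi(t_3)+y,0)\big)$.
\end{itemize}
As before, we first fix $\ell_1$, independent of $\varepsilon$, so large that $\mathsf C^-\cup\mathsf C^+$ covers $[0,L]$ at all times. In view of \eqref{light}, Proposition~\ref{prop:layer} then applies to both layers if $\varepsilon$ is small. We fix such an $\varepsilon$.

Let us relabel the particles of $\mathsf A$ that lie in $[\xi(t_2),L]$ at time $t_2$, using their distance to $\xi(t_2)$ at that time. We obtain a body with the same $r$ as $\mathsf C^+$. For $t$ near $t_2$, it has the same trace at $y=0$. Its Jacobian is $J^{\mathsf A}/J^{\mathsf A}(t_2,\cdot)$, whose logarithm belongs to $\cG_{\Lambda_1}$. By Proposition~\ref{prop:layer}(b), the states of $\mathsf A$ and $\mathsf C^+$ coincide in $[0,L]$ at time $t_2$. In the same way, the states of $\mathsf B$ and $\mathsf C^-$ coincide in $[0,L]$ at time $t_3$.

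\smallskip
\noindent{\bf Step 3: Conclusion.} We define $(\rho,u)$ as the restriction to $[0,L]$ of
\[
\left\{
\begin{array}{ll}
\mathsf O & \mbox{for } t\in[0,t_1],\\[2pt]
\mathsf A\cup\mathsf O & \mbox{for } t\in[t_1,t_2],\\[2pt]
\mathsf C^-\cup\mathsf C^+ & \mbox{for } t\in[t_2,t_3],\\[2pt]
(\bar\rho,\bar u)\cup\mathsf B & \mbox{for } t\in[t_3,\tau_2].
\end{array}
\right.
\]
Each line covers $[0,L]$ and is a strong solution, by the gluing principle. The states match at $t_1$, $t_2$ and $t_3$. Since $\bar\xi(\tau_2)\geq L$, the final state is $(\bar\rho,\bar u)(\tau_2,\cdot)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
By the symmetry $(x,u)\mapsto(L-x,-u)$, we can assume that the integral curve $\bar\xi$ goes from left to right. For small $\delta'\in(0,\delta)$, there exist $0<\tau_1<\tau_2<T$ such that $\bar\xi(\tau_1)=-\delta'$, $\bar\xi(\tau_2)=L+\delta'$ and $\bar\xi$ stays between these values in $[\tau_1,\tau_2]$. By Proposition~\ref{prop:gev}, the trace of this particle is a path on $[\tau_1,\tau_2]$. We apply Proposition~\ref{prop:exchange} with $\xi_-=-\delta$, and we follow $(\bar\rho,\bar u)$ in $[\tau_2,T]$.
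\end{proof}

\section{Controllability to the rest states}\label{sec:rest}

In this section, $\bar\rho>0$ is a constant and we set
\[
\ell=L+2,\qquad \bar p=p(\bar\rho),\qquad c=\gamma\bar p,\qquad K=K_{\bar\rho}.
\]
In view of Proposition~\ref{prop:exchange}, we need a single body that enters the domain and stops exactly.

\begin{prop}\label{prop:stop}
There exist $T_1,T_2>0$ and a smooth body $(\bar\rho,X)$ on $[-T_1,T_2]\times[0,\ell]$, whose trace at $y=\ell$ is a path, such that
\[
X(\cdot,0)<0,\qquad X(-T_1,\ell)<0,\qquad X(t,y)=y-1\ \mbox{ for $t$ near $T_2$}.
\]
\end{prop}

We look for $X$ in the form $X=\xi(t)+\int_0^y(1+z)$. Then $S+\bar p=(\partial_t+c)z-\cN(z)$, where
\[
\cN(z)=F_0(z)+\partial_tF_1(z),\qquad F_0(z)=cz-\bar p\big(1-(1+z)^{-\gamma}\big),\qquad F_1(z)=z-\log(1+z).
\]
Both $F_i$ are power series that converge for $|z|<1$ and have no constant or linear term. Equation \eqref{Lag} holds if
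\begin{equation}\label{eqz}
Pz:=(\partial_t+c)z-K\partial_t^2z=b_0(t)+y\,b_1(t)+\cN(z),\qquad \bar\rho\,\xi''=b_1 .
\end{equation}
The functions $b_0$ and $b_1$ are at our disposal. We denote by $\mathcal B$ the space of functions $b_0(t)+yb_1(t)$, with $b_0$ and $b_1$ compactly supported and of Gevrey order $3/2$.

\subsection{The linear problem}

We use the spaces $\cA_\omega$ with $I=\R$, $\phi(y)=y$ and $\eta_0=4\bar\rho e^\ell$. For $\omega=e^{\kappa t}$, we write $\cA_\kappa$ and $\|\cdot\|_\kappa$. We also set $\cY_\kappa=\{f+\partial_tg:f,g\in\cA_\kappa\}$, with the norm $\inf(\|f\|_\kappa+\|g\|_\kappa)$. Since $3/2<2$, we have $\theta\in\cA$ and $\mathcal B\subset\cA_\kappa$ for all $\kappa$.

The operator $\partial_t+c$ has a forward and a backward inverse:
\[
R_+g(t)=\int_0^\infty e^{-c\tau}g(t-\tau)\,d\tau,\qquad R_-g(t)=-\int_0^\infty e^{c\tau}g(t+\tau)\,d\tau .
\]
In the next statement, the sign is $+$ if $\kappa<c$ and $-$ if $\kappa>c$.

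\begin{lem}\label{lem:G}
For $\kappa\neq c$, the series
\begin{equation}\label{G}
G_\pm=\sum_{n\geq0}K^n\partial_t^{2n}R_\pm^{n+1}
\end{equation}
converges in the space of bounded operators from $\cY_\kappa$ to $\cA_\kappa$, and $PG_\pm g=g$. If $g$ vanishes for $t\leq t_0$, so does $G_+g$. If $g$ vanishes for $t\geq t_0$, so does $G_-g$.
\end{lem}

\begin{proof}
The operator $R_\pm$ commutes with $\partial_t$ and $K$, and its norm in $\cA_\kappa$ is at most $|\kappa-c|^{-1}$. Since $R_\pm\partial_t={\rm Id}-cR_\pm$, it is also bounded from $\cY_\kappa$ to $\cA_\kappa$. Moreover,
\[
K\partial_t^2R_\pm=K\partial_t-cK+c^2KR_\pm .
\]
Let us use in $\cA_\kappa$ the equivalent norm with weight $e^{\kappa t-\beta y}$, where $\beta>0$. By Lemma~\ref{lem:alg}(d), the norm of $K\partial_t$ is at most $1/4$. The norm of $K$ is at most $\bar\rho/\beta^2$. Thus, for large $\beta$, the norm of $K\partial_t^2R_\pm$ is at most $1/2$, and \eqref{G} converges. The function $z=G_\pm g$ satisfies $z=R_\pm g+K\partial_t^2R_\pm z$, and we apply $\partial_t+c$ to this identity. The assertions on the supports hold for each term of the series.
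\end{proof}

\subsection{An approximation result}

We fix $\kappa_0=3c/4$ and $\kappa_1=2\kappa_0$, so that $\kappa_0<c<\kappa_1$. Let
\[
\omega_*=\min(e^{\kappa_0t},e^{\kappa_1t}),\qquad\omega_+=\max(1,e^{\kappa_0t}).
\]
We denote the corresponding norms by $\|\cdot\|_*$ and $\|\cdot\|_+$, and the first space by $\cA_*$. Note that
\begin{equation}\label{weights}
\omega_*\,\omega_+=e^{\kappa_1t}\qquad\mbox{and}\qquad\|f\|_*\leq\|f\|_\kappa\quad\forall\kappa\in[\kappa_0,\kappa_1].
\end{equation}
The next lemma says that a forward solution can be approximated by backward solutions, if we are allowed to change $b_0$ and $b_1$.

\begin{lem}\label{lem:runge}
If $g\in\cY_{\kappa_0}\cap\cY_{\kappa_1}$, then $G_+g-G_-g$ belongs to the closure $\mathcal Z$ of $G_-\mathcal B$ in $\cA_*$.
\end{lem}

\begin{proof}
We can work with complex-valued functions and take real parts at the end. Let $\Pi$ be the strip $-\kappa_1<\operatorname{Re}s<-\kappa_0$, which contains $-c$ but not $0$. The mapping $s\mapsto e^{st}$ is holomorphic from $\Pi$ into $\cA_*$. For $f\in C^0([0,\ell])$, let us set
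\[
E(s)f=e^{st}\sum_{n\geq0}\frac{s^{2n}}{(s+c)^{n+1}}\,K^nf .
\]
The norm of $K^n$ in $C^0([0,\ell])$ is at most $(\bar\rho\ell^2)^n/(2n)!$. Hence $E$ is holomorphic in $\Pi\setminus\{-c\}$, with values in the bounded operators from $C^0([0,\ell])$ to $\cA_*$.

\smallskip
\noindent{\bf Step 1: $E(s)f\in\mathcal Z$ for $f=1$ and $f=y$.} Assume first that $\operatorname{Re}s<-c$, and take $\kappa$ with $c<\kappa<-\operatorname{Re}s$. Let $b'=\theta(t)e^{st}f$ and $b''=(1-\theta(t))e^{st}f$. The functions $\theta(n-t)b'$ and $\theta(n+t)b''$ belong to $\mathcal B$. As $n\to\infty$, they converge to $b'$ in $\cA_\kappa$ and to $b''$ in $\cA_{\kappa_1}$, respectively. By Lemma~\ref{lem:G} and \eqref{weights}, we get $G_-b'+G_-b''\in\mathcal Z$. Since $R_-e^{st}=e^{st}/(s+c)$, formula \eqref{G} shows that this sum is $E(s)f$.

The set $\Pi\setminus\{-c\}$ is connected. By analytic continuation in the quotient $\cA_*/\mathcal Z$, we have $E(s)f\in\mathcal Z$ for every $s$ in this set.

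\smallskip
\noindent{\bf Step 2: Contour integrals.} Let $\Gamma\subset\Pi$ be a circle centered at $-c$. Let $W$ be the set of $f\in C^0([0,\ell])$ such that
\[
\oint_\Gamma\psi(s)E(s)f\,ds\in\mathcal Z\quad\mbox{for every $\psi$ holomorphic in $\Pi$}.
\]
This is a closed subspace, and it contains $1$ and $y$ by Step 1. We have
\[
E(s)Kf=\frac{s+c}{s^2}\,E(s)f-\frac{e^{st}}{s^2}\,f ,
\]
and the last term is holomorphic in the whole of $\Pi$. Therefore, $KW\subset W$. So $W$ contains all polynomials, and $W=C^0([0,\ell])$.

\smallskip
\noindent{\bf Step 3: Conclusion.} The function $\widehat g(s)=\int_\R e^{-st}g(t,\cdot)\,dt$ is holomorphic from $\Pi$ into $C^0([0,\ell])$. For each $n\geq0$,
\[
(R_+^{n+1}-R_-^{n+1})g=\int_\R\frac{(t-\tau)^n}{n!}e^{-c(t-\tau)}g(\tau,\cdot)\,d\tau
=\frac1{2\pi i}\oint_\Gamma\frac{e^{st}\,\widehat g(s)}{(s+c)^{n+1}}\,ds .
\]
Inserting this in \eqref{G}, we find that
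\[
G_+g-G_-g=\frac1{2\pi i}\oint_\Gamma E(s)\widehat g(s)\,ds .
\]
The Taylor series of $\widehat g$ at $-c$ converges uniformly on $\Gamma$. By Step 2, each of its terms contributes an element of $\mathcal Z$.
\end{proof}

\subsection{A trajectory that stops exactly}

We now prove Proposition~\ref{prop:stop}. Since $\omega_+\geq1$, the norm $\|\cdot\|_+$ is submultiplicative. Let us expand the $F_i$ in power series and factor out $z-\widetilde z$. From Lemma~\ref{lem:alg}(a) and \eqref{weights}, we get
\begin{equation}\label{quad}
\|\cN(z)-\cN(\widetilde z)\|_{\cY_{\kappa_1}}\leq\sum_{i=0}^1\|F_i(z)-F_i(\widetilde z)\|_{\kappa_1}\leq C\big(\|z\|_++\|\widetilde z\|_+\big)\|z-\widetilde z\|_*
\end{equation}
whenever $\|z\|_+,\|\widetilde z\|_+\leq1/2$. Two small parameters will be used: first $U$, and then $\varepsilon$. The constants $C$ depend on neither of them, while $C_U$ may depend on $U$.

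\smallskip
\noindent{\bf Step 1: Stopping in infinite time.} Let $\xi^0$ be defined by $(\xi^0)'=U(1-\theta)$ and $\xi^0=-1$ for $t\geq1$. Let $b^0=\bar\rho\,y\,(\xi^0)''\in\mathcal B$. We consider the equation
\[
z^0=G_+\big(b^0+\cN(z^0)\big)
\]
in the subspace of $\cA_{\kappa_0}$ formed by the functions that vanish for $t\leq0$. For such functions, $\|\cdot\|_+=\|\cdot\|_*=\|\cdot\|_{\kappa_0}\leq\|\cdot\|_{\kappa_1}$. By Lemma~\ref{lem:G}, \eqref{quad} and the contraction principle, there is a solution for small $U$, and
\[
\|z^0\|_+\leq CU,\qquad g^0:=b^0+\cN(z^0)\in\cY_{\kappa_0}\cap\cY_{\kappa_1}.
\]
It describes a uniform body that moves with speed $U$ for $t\leq0$ and tends to rest as $t\to\infty$.

\smallskip
\noindent{\bf Step 2: Stopping in finite time.} Let us set $T_1=2\ell/U$ and $\chi(t)=\theta(t+T_1+1)$. Then $\chi z^0=z^0$, and $\|\chi\|$ does not depend on $U$. By Lemma~\ref{lem:runge}, for any $\varepsilon>0$ there exists $b=b_0+yb_1\in\mathcal B$ such that
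\begin{equation}\label{choiceb}
\|G_-(g^0+b)-z^0\|_*\leq\varepsilon/2 .
\end{equation}
On the ball $B_\varepsilon=\{z\in\cA_*:\|z-z^0\|_*\leq\varepsilon\}$, we consider the mapping
\[
\Phi(z)=G_-\big(b^0+b+\cN(\chi z)\big).
\]
On the support of $\chi$, we have $\omega_+\leq C_U\omega_*$. Hence $\|\chi z\|_+\leq CU+C_U\varepsilon$ for $z\in B_\varepsilon$. From Lemma~\ref{lem:G}, \eqref{weights} and \eqref{quad}, it follows that
\[
\|\Phi(z)-\Phi(\widetilde z)\|_*\leq\|\Phi(z)-\Phi(\widetilde z)\|_{\kappa_1}\leq(CU+C_U\varepsilon)\,\|z-\widetilde z\|_* .
\]
These constants do not depend on $b$. We fix $U$ small and then take $\varepsilon$ small, so that $\|\chi z\|_+\leq1/2$ in $B_\varepsilon$ and the Lipschitz constant is at most $1/2$. By \eqref{choiceb}, $\|\Phi(z^0)-z^0\|_*\leq\varepsilon/2$. So $\Phi$ is a contraction of $B_\varepsilon$. Let $z$ be its fixed point.

Let us see that $z$ vanishes for large $t$. Since $\Phi(z^0)\in\cA_{\kappa_1}$, the functions $\theta(n-t)\Phi(z^0)$ converge to $\Phi(z^0)$ in $\cA_*$. Choose $n$ so large that this function belongs to $B_\varepsilon$ and that $b^0$ and $b$ vanish for $t\geq n$. By Lemma~\ref{lem:G}, all its iterates by $\Phi$ vanish for $t\geq n$, and so does their limit $z$. We set $T_2=n+1$.

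\smallskip
\noindent{\bf Step 3: The body.} Let $\xi$ be defined by $\bar\rho\,\xi''=\bar\rho\,(\xi^0)''+b_1$ and $\xi=-1$ for $t\geq n$. Let $X=\xi+\int_0^y(1+z)$. For $t\geq-T_1$, we have $\chi=1$ and $|z|\leq1/2$, and \eqref{eqz} holds with $b^0+b$ in place of $b_0+yb_1$. Thus, $X$ solves \eqref{Lag} there, and $X=y-1$ for $t\geq n$.

This solution is smooth. Indeed, $S+\bar p=b^0+b+Kz_{tt}$ and its time derivatives have two more derivatives in $y$ than $z$ and its time derivatives. On the other hand, $J=1+z$ solves the ordinary differential equation $J_t=J(S+\bar pJ^{-\gamma})$ with $J(n,\cdot)=1$, so it is as regular in $y$ as $S$. We conclude by induction. Since $z\in\cA_*$ and $\log J=z-F_1(z)$, the trace at $y=\ell$ is a path.

It remains to locate the body. We have $b=P(\Phi(z^0)-z^0)$, whence $|b_1|\leq C\varepsilon/\omega_*$. Integrating twice from $+\infty$, we obtain $|\xi-\xi^0|\leq C_U\varepsilon$ in $[-T_1,\infty)$. We can assume that $\varepsilon$ was chosen so that this is at most $1/2$. Since $\xi^0\leq-1$, we get $X(\cdot,0)<0$. Finally,
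\[
X(-T_1,\ell)\leq\xi^0(-T_1)+\frac12+\frac{3\ell}2\leq-1-UT_1+\frac12+\frac{3\ell}2<0 .
\]
This proves Proposition~\ref{prop:stop}.\qed

\subsection{Global exact controllability}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Let $T_*=T_1+T_2$, with $T_1$ and $T_2$ as in Proposition~\ref{prop:stop}, and let $T>T_*$. We translate the body in time so that it is defined on $[T-T_*,T]$. Then, we apply Proposition~\ref{prop:exchange} with $\tau_1=T-T_*$, $\tau_2=T$, $\xi_-=X(\cdot,0)$ and $\bar\xi=X(\cdot,\ell)$. At time $T$, the body is at rest with density $\bar\rho$ and occupies $[-1,L+1]$.
\end{proof}

\subsection{Dimensions two and three}

We need two known results on \eqref{NSN}.

\begin{enumerate}
\item[(i)] {\it Stability of constant states on a torus.} Let $\bar\rho>0$ and $\bar u\in\R^N$ be constant. Consider data with $(\rho_0-\bar\rho,u_0-\bar u)$ small in $H^3$, such that the means of $\rho_0$ and $\rho_0u_0$ are $\bar\rho$ and $\bar\rho\bar u$. Then the solution is global and, for some $\sigma>0$,
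\[
\|(\rho-\bar\rho,u-\bar u)(t)\|_{H^3}\leq Ce^{-\sigma t}\|(\rho_0-\bar\rho,u_0-\bar u)\|_{H^3}.
\]
This is the standard periodic form of the energy estimate of Matsumura and Nishida \cite{MN}. The dissipation $\|\nabla\rho\|_{H^2}^2+\|\nabla u\|_{H^3}^2$ controls the energy, by Poincar\'e's inequality and the conservation of mass and momentum. By Galilean invariance, neither the constants nor the smallness condition depend on $\bar u$.

\item[(ii)] {\it Local controllability to moving constant states} \cite{EGG}. Assume that $\bar u\neq0$ and that $T'|\bar u|$ is larger than the width of $\Omega$ in the direction of $\bar u$. Then any state close enough to $(\bar\rho,\bar u)$ in $H^2(\Omega)$ can be driven to $(\bar\rho,\bar u)$ in time $T'$, by a solution with $\rho\in C^0(H^2)$ and $u\in C^0(H^2)\cap L^2(H^3)$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm3}]
We can assume that $\Omega\subset\{0<x_1<L\}$, and we embed $\overline\Omega$ in a large torus. Let $U>0$. We extend the data to the torus and correct them by multiples of a bump function supported outside $\overline\Omega$. In this way, the means of the density and the momentum become $\bar\rho$ and $\bar\rho Ue_1$, and the $H^3$ distance to $(\bar\rho,Ue_1)$ is at most $C(\delta+U)$.

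Let us fix $U$ and $\delta$ so small that (i) applies. After a time independent of the data, the restriction of the free solution to $\Omega$ satisfies the smallness condition in (ii). We can thus reach $(\bar\rho,Ue_1)$ exactly, at a fixed time.

Finally, the solutions to \eqref{NS} with viscosity $2\mu+\mu'>0$ furnish solutions $(\rho(t,x_1),u(t,x_1)e_1)$ to \eqref{NSN}. By Theorem~\ref{thm2}, one of them goes from $(\bar\rho,Ue_1)$ to $(\bar\rho,0)$.
\end{proof}

\section{Additional comments and questions}\label{sec:comments}

\subsection{The time needed to stop}

The time $T_*$ is not explicit, because Lemma~\ref{lem:runge} is qualitative. We do not know whether it can always be taken arbitrarily small.

It can be taken small when $\bar\rho$ is small. Given $T>0$, consider a path on $[T/2,T]$ with $\varrho\equiv\bar\rho$, $\xi(T/2)=-1$ and $\xi=L$ near $T$. If $\bar\rho$ is small enough, Proposition~\ref{prop:layer} attaches to its left a layer with $r\equiv\bar\rho$ and $t_*=T$, whose far end stays in $\{x<0\}$. By part (b) of that proposition, the layer is at rest near $T$. Proposition~\ref{prop:exchange} then shows that $(\bar\rho,0)$ is reached at time $T$ from any initial state.

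\subsection{Cost of the controls and density-dependent viscosities}

Our controls are large and the density becomes very small, although it remains positive. We have not estimated the cost. The construction uses in an essential way that the viscosity does not vanish with the density. What happens for $\mu(\rho)=\rho^\beta$ with $\beta>0$, in particular for the viscous shallow water system?

\subsection{Large data in higher dimensions}

Theorem~\ref{thm3} is only local. In one dimension, Kazhikhov's theorem allows us to push the initial gas at any speed without creating singularities. We have no substitute for this step when $N\geq2$, and the global exact controllability of \eqref{NSN} is not settled here.

\end{document}
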